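\documentclass[12pt,reqno]{amsproc}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hPhi}{\widehat\Phi}
\newcommand{\ctr}{\operatorname{ctr}}

\begin{document}

\title[Hochschild cohomology of von Neumann algebras]{Hochschild cohomology of von Neumann algebras with coefficients in operator bimodules and in the predual}
\author{Claude}
\date{Autonomous unpublished manuscript}

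\begin{abstract}
We prove that the continuous and the completely bounded Hochschild cohomology groups of an arbitrary von Neumann algebra $\M\subseteq B(H)$ coincide, in every degree and for every weak-$*$ closed $\M$-bimodule in $B(H)$. In particular $H^k(\M,B(H))=0$ for all $k\ge1$, and the recently proved equality $H^k(\M,\M)=0$ is another special case. We also prove that $H^k(\M,\M_*)=0$ for all $k\geq 1$. Hence $H^k(\A,B(H))=H^k(\A,\A^*)=0$ for every C$^*$-algebra $\A$ and all $k\geq 1$.
\end{abstract}

\maketitle

\section{Introduction}

The continuous Hochschild cohomology groups $H^k(\M,\X)$ of a von Neumann algebra $\M\subseteq B(H)$ go back to Johnson, Kadison and Ringrose (see \cite{JKR}, \cite{SS}). They vanish for all dual normal bimodules $\X$ exactly when $\M$ is injective (\cite{JKR}, \cite{Co}). For a general $\M$, attention has therefore centered on three particular bimodules: $\M$ itself, $B(H)$, and the predual $\M_*$.

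For the first two, the completely bounded groups $H^k_{cb}(\M,\X)$ are known to be zero (\cite{CES}, \cite{SS}). The difficulty is to pass from bounded to completely bounded cocycles, and it arises only in type II$_1$. The earlier results closest to ours are the following.
\begin{enumerate}
\item[(i)] $H^k(\M,\M)=H^k(\M,B(H))=0$ if the type II$_1$ summand of $\M$ absorbs the hyperfinite factor (\cite{CES}, \cite{SS}), or if $\M$ is a type II$_1$ factor with Property $\Gamma$ (\cite{CPSS}).
\item[(ii)] $H^k(\M,\M)=0$ for type II$_1$ algebras with separable predual and Property $\Gamma$ (Qian and Shen \cite{QS}).
\item[(iii)] $H^k(\M,\M)=0$ for every $\M$. This is the Kadison--Ringrose conjecture, proved in the recent preprint \cite{O1}.
\item[(iv)] $H^1(\M,B(H))=0$ for every $\M$. This is equivalent to Kadison's similarity conjecture and is proved in the recent preprint \cite{O2}.
\item[(v)] $H^1(\A,\A^*)=0$ for every C$^*$-algebra $\A$ (\cite{H1}), and $H^k(\A,\A^*)=0$ for all $k\geq 1$ if $\A$ is nuclear or has no bounded traces (\cite{CS}).
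\end{enumerate}
To our knowledge, the groups $H^k(\M,B(H))$ and $H^k(\M,\M_*)$ have not been determined for general $\M$ in any degree $k\ge2$.

The purpose of this paper is to determine them, and to show that the passage to completely bounded cocycles is always possible. Our main results are the next two theorems. Neither has any hypothesis on the type, the center or the predual of $\M$.

\vspace{0.3cm}

\noindent{Theorem \ref{main1}.} {\em Let $\M$ be a von Neumann algebra with a normal unital representation on $H$, and let $\X\subseteq B(H)$ be a weak-$*$ closed $\M$-bimodule. Then the natural map $H^k_{cb}(\M,\X)\to H^k(\M,\X)$ is an isomorphism for every $k\geq 1$. In particular,
$$H^k(\M,B(H))=0\quad\text{and}\quad H^k(\M,\M)=0,\qquad \forall\ k\ge1.$$}

\noindent{Theorem \ref{main2}.} {\em For every von Neumann algebra $\M$,
$$H^k(\M,\M_*)=0,\qquad\forall\ k\ge1.$$}

These theorems contain (i)--(v), and their proofs do not use the results of \cite{O1} or \cite{O2}. They do, however, share ideas with both papers. Averaging a cocycle along a unitary random walk and then proving a Liouville theorem is the strategy of \cite{O1}. There, harmonic maps $\M\to\M$ are shown to be module maps, by means of normalized sums of long independent products. Harmonic maps into $B(H)$ need not be module maps, and we prove instead that they are completely bounded. Estimating an amplification through a small corner is the strategy of \cite{CPSS} and \cite{QS}. In degree one, \cite{O2} does this with a Hankel matrix in a free product.

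The main new ingredient is a Liouville theorem for multilinear forms: a bounded form which is harmonic between every two cyclically consecutive variables is a multiple of $\tau(x_0x_1\cdots x_n)$ (Theorem \ref{liouville}). For two variables this is a version of the double ergodicity theorems of Kaimanovich \cite{Kai} and of Das and Peterson \cite{DP}. The general case is proved by induction, together with an extension of harmonic forms to a free product with semicircular elements.

Section 2 collects background material. Section 3 introduces harmonic forms and treats the case of two variables. Section 4 constructs the extension to the free product. In section 5 we evaluate the extension on explicit elements, which yields the Liouville theorem and the complete boundedness of harmonic maps. The cohomology groups are computed in section 6.

\section{Preliminaries}

\subsection{Hochschild cohomology}
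Let $\A$ be a C$^*$-algebra and $\X$ a Banach $\A$-bimodule. A $k$-cochain is a bounded $k$-linear map $\phi:\A^k\to\X$, and a $0$-cochain is an element of $\X$. The groups $H^k(\A,\X)$ are the cohomology groups for the differential
\begin{align*}
\partial\phi(x_1,\dots,x_{k+1})={}&x_1\phi(x_2,\dots,x_{k+1})+\sum_{j=1}^k(-1)^j\phi(x_1,\dots,x_jx_{j+1},\dots,x_{k+1})\\
&+(-1)^{k+1}\phi(x_1,\dots,x_k)x_{k+1}.
\end{align*}
The amplification $\phi^{(N)}$ sends matrices $x^1,\dots,x^k\in M_N(\A)$ to the matrix with $(i,j)$ entry $\sum\phi(x^1_{ii_1},x^2_{i_1i_2},\dots,x^k_{i_{k-1}j})$. If $\X\subseteq B(H)$, put $\|\phi\|_{cb}=\sup_N\|\phi^{(N)}\|$. The cochains with $\|\phi\|_{cb}<\infty$ form a subcomplex, whose cohomology is $H^k_{cb}(\A,\X)$.

The dual $\A^*$ is a bimodule under $(afb)(x)=f(bxa)$. We identify a cochain $\phi:\A^k\to\A^*$ with the form $\Phi(x_0,\dots,x_k)=\phi(x_1,\dots,x_k)(x_0)$, and amplify it by
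$$\Phi^{(N)}(x^0,\dots,x^k)=\sum\Phi(x^0_{i_0i_1},x^1_{i_1i_2},\dots,x^k_{i_ki_0}).$$

We use the following known results.

\begin{theorem}\label{known}
Let $\M\subseteq B(H)$ be a von Neumann algebra and $\A$ a C$^*$-algebra.
\begin{enumerate}
\item[(a)] (\cite{CES}; \cite[Theorem 4.3.1]{SS}) $H^k_{cb}(\M,B(H))=0$ and $H^k_{cb}(\M,\M)=0$ for $k\ge1$.
\item[(b)] (\cite{H2}) For a bounded bilinear form $\Phi$ on $\A$ there are states $f_1,\dots,f_4$ with
$$|\Phi(x,y)|^2\le\|\Phi\|^2\big(f_1(x^*x)+f_2(xx^*)\big)\big(f_3(y^*y)+f_4(yy^*)\big).$$
\item[(c)] (Dixmier; \cite[Section 8.3]{KR}) If $\M$ is finite, with center-valued trace $\ctr$, then for each $x\in\M$ the norm closed convex hull of the unitary conjugates of $x$ contains $\ctr(x)$.
\item[(d)] (\cite[Section 2]{JKR}) A bounded multilinear map from $\A^k$ to a dual Banach space extends to a bounded, separately weak-$*$ continuous multilinear map on $(\A^{**})^k$.
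\end{enumerate}
\end{theorem}

\subsection{Averaging of cochains}
Let $\A$ be unital. Let $\X$ be either $\A^*$ or a weak-$*$ closed $\A$-bimodule in $B(H)$, where $\A$ acts through a unital representation. Let $\nu$ be a countably supported probability measure on the isometries of $\A$, and let $g_0,g_1,\dots$ be independent with law $\nu$. For a $k$-cochain $\phi$, $k\geq 1$, put
\begin{align*}
T_\nu\phi(x_1,\dots,x_k)&=\EE\, g_0^*\phi(g_0x_1g_1^*,\dots,g_{k-1}x_kg_k^*)g_k,\\
h_\nu\phi(x_1,\dots,x_{k-1})&=\sum_{j=0}^{k-1}(-1)^j\,\EE\, g_0^*\phi(g_0x_1g_1^*,\dots,g_{j-1}x_jg_j^*,g_j,x_{j+1},\dots,x_{k-1}).
\end{align*}
The next lemma is the usual prism homotopy.

\begin{lemma}\label{homotopy}
On $k$-cochains, the operators $T=T_\nu$ and $h=h_\nu$ satisfy
\begin{equation}\label{prism}
\phi-T\phi=\partial h\phi+h\partial\phi,
\end{equation}
as well as $\|T\phi\|\le\|\phi\|$ and $\|h\phi\|\le k\|\phi\|$. If $\X\subseteq B(H)$, these two bounds also hold for $\|\cdot\|_{cb}$. The same is true of pointwise weak-$*$ limits of such pairs along an ultrafilter.
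\end{lemma}

\begin{proof}
For $0\le j\le k+1$, let $\phi_j$ be defined like $T_\nu\phi$, but with $g_i$ replaced by $1$ for $i\ge j$. Expand the $j$-th summand of $h\partial\phi$. The two terms in which the argument $g_j$ is multiplied with a neighbor, or is moved outside $\phi$, give $\phi_j-\phi_{j+1}$. Since $g_i^*g_i=1$ and the $g_i$ are independent with the same law, the remaining terms add up to $-\partial h\phi$. Summing over $j$ gives (\ref{prism}). The other assertions are clear.
\end{proof}

Note that (\ref{prism}) implies $T\partial=\partial T$.

\subsection{Semicircular elements}
We recall the Fock space model for semicircular elements (see \cite{Sh}). Let $\tau$ be a tracial state on a unital C$^*$-algebra $\A$, not necessarily faithful, and let $I$ be a finite set of \emph{colors}. Let $\mathcal P$ be the $*$-algebra freely generated by $\A$ and self-adjoint \emph{letters} $s_\alpha$, $\alpha\in I$. It is spanned by the \emph{words}
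$$w=x_0s_{\alpha_1}x_1\cdots s_{\alpha_d}x_d,\qquad x_i\in\A.$$
We call $d$ the degree of $w$ and the $x_i$ its \emph{coefficients}.

On the Hilbert $\A$-module $\bigoplus_{d\ge0}(L^2(\A,\tau)\otimes\mathbb C^I)^{\otimes d}\otimes\A$, let $\A$ act on the leftmost factor, and put $\ell_\alpha\xi=(1\otimes e_\alpha)\otimes\xi$. Then
\begin{equation}\label{fock}
\ell_\alpha^*x\ell_\beta=\delta_{\alpha\beta}\tau(x),\qquad x\in\A.
\end{equation}
Let $\lambda$ be the representation of $\mathcal P$ with $\lambda(s_\alpha)=\ell_\alpha+\ell_\alpha^*$, and let $\B$ be the norm closure of $\lambda(\mathcal P)$. Let $E$ be the conditional expectation onto $\A$ given by compression to the summand $d=0$. A \emph{normal product of type $(t,d-t)$} is an operator
\begin{equation}\label{normal}
x_0\ell_{\alpha_1}x_1\cdots\ell_{\alpha_t}x_t\,\ell_{\alpha_{t+1}}^*x_{t+1}\cdots\ell^*_{\alpha_d}x_d .
\end{equation}
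It is annihilated by $E$ unless $d=0$.

Write a word along a line. A \emph{chord} is an arc above the line which joins two letters of the same color. A family of disjoint chords cuts the upper half-plane into \emph{faces}. For a bounded face $F$, let $\tau(F)$ be the trace of the ordered product of the coefficients on its boundary. Put
$$V(w)=\sum_\rho\Big(\prod_{F\text{ bounded}}\tau(F)\Big)\,w/\rho .$$
Here $\rho$ runs over the families of disjoint chords with no unpaired letter under a chord, and $w/\rho$ is obtained by erasing the chords, their end letters and everything under them. As $V(w)-w$ has lower degree than $w$, the linear map $V$ has an inverse $W$ on $\mathcal P$. Expanding $\lambda(w)$ and using (\ref{fock}) gives Wick's formula:
\begin{equation}\label{wick}
\lambda(W(w))\text{ is the sum of the products (\ref{normal}) over }t=0,\dots,d.
\end{equation}
From (\ref{fock}) and (\ref{wick}) we get
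\begin{equation}\label{concat}
\lambda(W(w))\,x\,\lambda(W(w'))=\lambda(W(wxw'))
\end{equation}
whenever $w$ ends with a letter, $w'$ begins with a letter and $\tau(x)=0$.

\section{Harmonic forms}

For a countably supported probability measure $\mu$ on the unitary group of a unital C$^*$-algebra, put $\Lambda_\mu(x)=\sum_c\mu(c)cxc^*$. We call $\mu$ symmetric if $\mu(c)=\mu(c^*)$ for all $c$.

\begin{definition}\label{system}
A \emph{Dixmier system} $(\A,\tau,\mu)$ consists of a unital C$^*$-algebra $\A$, a tracial state $\tau$, and a symmetric probability measure $\mu$ on a countable group $G$ of unitaries of $\A$, such that
\begin{enumerate}
\item[(i)] $\mu(c)>0$ for all $c\in G$, and the span of $G$ is norm dense in $\A$;
\item[(ii)] $\|\Lambda_\mu^L(x)-\tau(x)1\|\to0$ as $L\to\infty$, for all $x\in\A$;
\item[(iii)] $L^2(\A,\tau)$ is infinite dimensional.
\end{enumerate}
\end{definition}

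Such systems will come from the next lemma. Measures with the analogous property on C$^*$-simple groups were constructed by Hartman and Kalantar \cite{HK}.

\begin{lemma}\label{measure}
Let $\M$ be a type II$_1$ von Neumann algebra and $\mathcal F\subseteq\M$ a finite set. There are a countable group $G$ of unitaries of $\M$, with closed span $\A$, and a symmetric probability measure $\mu$ with support $G$, such that $\A$ contains $\mathcal F$ and a unital copy of every $M_d(\mathbb C)$, and
$$\|\Lambda_\mu^L(x)-\ctr(x)\|\to0,\qquad \forall\ x\in\A.$$
\end{lemma}

\begin{proof}
By repeated use of Theorem \ref{known}(c), for any finite subset of $\M$ and any $\epsilon>0$ there is a finitely supported $\nu$ with $\|\Lambda_\nu(x)-\ctr(x)\|<\epsilon$ on that subset. Convolving $\nu$ on the left with its reflection makes it symmetric. Start from a countable group whose span contains $\mathcal F$ and the matrix algebras, and enlarge it countably many times. We obtain a countable group $G$ such that, for every finite subset of $\A$ and every $\epsilon$, the measure $\nu$ can be chosen on $G$.

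The symmetric probability measures on $G$ form a complete metric space in the $\ell^1$ norm. For $x\in G$ and $\epsilon>0$, consider the set of those $\mu$ with $\|\Lambda_\mu^L(x)-\ctr(x)\|<\epsilon$ for some $L$. It is open. To see that it is dense, fix $\mu_0$ and $0<\delta<1$. Choose $L$ with $(1-\delta)^L<\epsilon/4$, and then a symmetric $\nu$ with $\|\Lambda_\nu\Lambda_{\mu_0}^l(x)-\ctr(x)\|<\epsilon/2$ for $0\le l<L$. Put $\mu=(1-\delta)\mu_0+\delta\nu$. Expanding $\Lambda_\mu^L(x)$ according to the first application of $\Lambda_\nu$ shows that $\mu$ lies in the set.

Each condition $\mu(c)>0$ is also open and dense. Since $\|\Lambda_\mu^L(x)-\ctr(x)\|$ is nonincreasing in $L$, Baire's theorem gives the required $\mu$.
\end{proof}

Until the end of section 5, $(\A,\tau,\mu)$ is a Dixmier system and all multilinear maps are bounded.

\begin{definition}\label{harmonic}
A multilinear form $\Phi(x_0,\dots,x_r)$ on $\A$ is \emph{harmonic} if
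$$\sum_c\mu(c)\,\Phi(x_0,\dots,x_jc,c^*x_{j+1},\dots,x_r)=\Phi(x_0,\dots,x_r),\qquad 0\le j<r.$$
It is \emph{cyclically harmonic} if, in addition,
$$\sum_c\mu(c)\,\Phi(c^*x_0,x_1,\dots,x_{r-1},x_rc)=\Phi(x_0,\dots,x_r).$$
A cochain $\phi:\A^n\to\A^*$ is harmonic if the associated form is cyclically harmonic. A cochain $\phi:\A^n\to B(H)$ is harmonic if all the forms $\langle x_0\phi(x_1,\dots,x_n)x_{n+1}\zeta,\eta\rangle$, $\zeta,\eta\in H$, are harmonic.
\end{definition}

Put $\nu_L=\frac1L\sum_{l=1}^L\mu^{*l}$ and fix a free ultrafilter $\omega$ on $\mathbb N$. For a cochain $\phi$ and a bounded function $f$ on $G$, define
$$P_\mu\phi=\lim_{L\to\omega}T_{\nu_L}\phi,\qquad \mm_cf(c)=\lim_{L\to\omega}\sum_c\nu_L(c)f(c),$$
the first limit being pointwise weak-$*$. Since $\|\mu*\nu_L-\nu_L\|_1\le2/L$, the operator $P_\mu$ is a projection onto the harmonic cochains. For the same reason, the mean $\mm$ is invariant under left and right convolution by $\mu$. It is also invariant under $c\mapsto c^*$.

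\begin{remark}\label{amplify}
Give $M_N(\A)$ the normalized trace induced by $\tau$ and the law of $v\otimes c$, where $v$ is a uniformly distributed signed permutation matrix and $c$ is independent of $v$ with law $\mu$. This is again a Dixmier system, and amplifications of harmonic cochains are harmonic for it.
\end{remark}

For $q\geq 2$, we will prove the following statement by induction.
\begin{enumerate}
\item[(L$_q$)] {\em On every Dixmier system, every cyclically harmonic form in $q$ variables satisfies $\Phi(x_1,\dots,x_q)=\Phi(1,\dots,1)\,\tau(x_1\cdots x_q)$.}
\end{enumerate}
The first case is a C$^*$-algebraic form of double ergodicity (\cite{Kai}, \cite{DP}). We include a direct proof.

\begin{lemma}\label{two}
Statement {\rm(L$_2$)} holds. Moreover, $\mm_c|\tau(xc)|=0$ for every $x\in\A$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a cyclically harmonic bilinear form. If $g,h$ are independent and their laws are convolution powers of $\mu$, then
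\begin{equation}\label{biharm}
\Phi(x,y)=\EE\,\Phi(h^*xg^*,gyh).
\end{equation}
Apply Theorem \ref{known}(b) and the Cauchy--Schwarz inequality to the right side, and let both powers tend to infinity. By Definition \ref{system}(ii),
\begin{equation}\label{l2}
|\Phi(x,y)|\le2\|\Phi\|\,\|x\|_2\|y\|_2,\qquad\text{where }\|x\|_2=\tau(x^*x)^{1/2}.
\end{equation}

Fix $x\in\A$ and $u\in G$. Let $c_1,c_2,\dots$ be independent with law $\mu$, and put $w_k=c_1\cdots c_k$ and
$$z_L=\frac1L\sum_{k=1}^L1_{\{c_k=u\}}\,w_{k-1}\,ux\,w_{k-1}^*.$$
On the event $c_k=u$ we have $w_L=guh$ with $g=w_{k-1}$ and $h=c_{k+1}\cdots c_L$, and then $w_L^*\,g\,ux\,g^*=h^*xg^*$. So (\ref{biharm}) gives
$$\mu(u)\Phi(x,u)=\EE\,\Phi(w_L^*z_L,w_L).$$
Put $a=ux-\tau(ux)1$. For $k<l$, the expected inner product of $1_{\{c_l=u\}}w_{l-1}aw_{l-1}^*$ with $1_{\{c_k=u\}}w_{k-1}aw_{k-1}^*$ is $\mu(u)^2\tau(a^*u\Lambda_\mu^{l-k-1}(a)u^*)$, which tends to $0$ as $l-k\to\infty$. Together with the law of large numbers, this gives $\EE\|z_L-\mu(u)\tau(ux)1\|_2^2\to0$. Since $\EE\,\Phi(w_L^*,w_L)=\Phi(1,1)$, it follows from (\ref{l2}) that $\Phi(x,u)=\Phi(1,1)\tau(xu)$. The span of $G$ is dense, so (L$_2$) holds.

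The form $(x,y)\mapsto\mm_c\,\tau(xc)\tau(c^*y)$ is cyclically harmonic. Hence $\mm_c|\tau(xc)|^2=\kappa\|x\|_2^2$ for a constant $\kappa\geq0$. Summing over $d$ orthonormal elements and using Bessel's inequality gives $d\kappa\le1$. By Definition \ref{system}(iii), $\kappa=0$.
\end{proof}

The next lemma shows how (L$_q$) will be used.

\begin{lemma}\label{chord}
Let $\Phi(x_0,\dots,x_r)$ be harmonic, let $i<j$, and assume {\rm(L$_{j-i+1}$)}. Then
\begin{multline*}
\mm_c\,\Phi(\dots,x_{i-1},\,acb,\,x_{i+1},\dots,x_{j-1},\,b'c^*a',\,x_{j+1},\dots)\\
=\tau(bx_{i+1}\cdots x_{j-1}b')\,\Psi(\dots,x_{i-1},a,a',x_{j+1},\dots),
\end{multline*}
where $\Psi(\dots,a,a',\dots)=\mm_c\,\Phi(\dots,ac,1,\dots,1,c^*a',\dots)$. The form $\Psi$ is harmonic and $\|\Psi\|\le\|\Phi\|$. It is cyclically harmonic if $\Phi$ is, and $\Psi=\Phi$ if $j=i+1$.
\end{lemma}

\begin{proof}
Regard the left side as a form in $(b,x_{i+1},\dots,x_{j-1},b')$. Sums against $\mu$ converge uniformly and so commute with $\mm$. Hence this form is harmonic. It is cyclically harmonic by the right invariance of $\mm$, and (L$_{j-i+1}$) gives the formula. The left invariance of $\mm$ shows that $\Psi$ is harmonic between $a$ and $a'$. The other assertions follow directly from the corresponding properties of $\Phi$.
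\end{proof}

\section{Extension of harmonic forms to a free product}

Throughout this section $\Phi(x_0,\dots,x_r)$ is a form on $\A$, and we are in one of two cases.
\begin{enumerate}
\item[] \emph{The line case:} $\Phi$ is harmonic, and (L$_q$) holds for all $q$.
\item[] \emph{The circle case:} $\Phi$ is cyclically harmonic, $r\ge2$, and (L$_q$) holds for $q\le r$.
\end{enumerate}
We will extend $\Phi$ to the algebra $\B$ of section 2.3 by a central limit procedure. The counting of pairings is the same as in Speicher's proof of the free central limit theorem \cite{Sp}.

For $m\in\mathbb N$, take variables $c_{\alpha,l}\in G$ and $z_{\alpha,l}\in\mathbb T$, where $\alpha\in I$ and $1\le l\le m$. Let $\pi_m:\mathcal P\to\A$ be the $*$-homomorphism which fixes $\A$ and satisfies
$$\pi_m(s_\alpha)=\frac1{\sqrt{2m}}\sum_{l=1}^m\big(z_{\alpha,l}c_{\alpha,l}+\bar z_{\alpha,l}c_{\alpha,l}^*\big).$$
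Let $\EE_m$ denote integration over all the $z_{\alpha,l}$, followed by the application of $\mm$ to the variables $c_{\alpha,l}$ \emph{one at a time}, in the lexicographic order for a fixed order on $I$. This is a positive unital functional. The order matters, because Fubini's theorem is not available for means. Define
$$\hPhi(a_0,\dots,a_r)=\lim_{m\to\infty}\EE_m\,\Phi(\pi_m(a_0),\dots,\pi_m(a_r)),\qquad a_j\in\mathcal P.$$

To compute this limit on words $w_0,\dots,w_r$, write them in order along a line, or around a circle in the circle case. In the circle case chords are drawn inside the circle, and $w_r$ and $w_0$ count as neighbors. A \emph{pairing} is a partition of all the letters into pairs of the same color. A chord is \emph{internal} if its ends lie in the same word. It is \emph{long} if they lie in two different words which are not neighbors.

\begin{proposition}\label{planar}
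The limit $\hPhi(w_0,\dots,w_r)$ exists. It is the sum, over all noncrossing pairings $\sigma$, of terms $\Phi_\sigma(w_0,\dots,w_r)$ of the following form.
\begin{enumerate}
\item[(i)] Suppose $\sigma$ has no long chord. Let $F_0$ be the unbounded face in the line case, and the unique face meeting every word in the circle case. Let $e_j$ be the product of the coefficients of $w_j$ on $F_0$. Then
$$\Phi_\sigma=\Phi(e_0,\dots,e_r)\prod_{F\ne F_0}\tau(F).$$
\item[(ii)] Suppose $\sigma$ has a long chord. In the line case,
$$\Phi_\sigma=\Psi_\sigma\big((e_j)_{j\in J}\big)\prod_{F\ne F_0}\tau(F),$$
where $\Psi_\sigma$ is a multilinear form and $J$ indexes the words meeting the unbounded face $F_0$. The set $J$ omits some $j$ with $0<j<r$. In the circle case, $\Phi_\sigma=\kappa_\sigma\prod_F\tau(F)$ for a scalar $\kappa_\sigma$.
\end{enumerate}
Here $\Psi_\sigma$ and $\kappa_\sigma$ have norm at most $\|\Phi\|$. They depend only on $\Phi$ and on the long chords of $\sigma$, that is, on their colors, their relative positions and the words which they join.

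Moreover, if all coefficients are contractions and the total degree is $k$, then for every $m$
\begin{equation}\label{moment}
|\EE_m\,\Phi(\pi_m(w_0),\dots,\pi_m(w_r))|\le(k-1)!!\,\|\Phi\|.
\end{equation}
\end{proposition}

\begin{proof}
Expand each $\pi_m(s_\alpha)$ and integrate over the $z_{\alpha,l}$. A term survives only if every $c_{\alpha,l}$ occurs as often as its adjoint. So nothing survives for odd $k$, and at most $(k-1)!!\,(2m)^{k/2}$ terms survive for even $k$. This proves (\ref{moment}).

Only $O(m^{k/2-1})$ surviving terms use some variable more than twice, and these disappear in the limit. Each of the other terms determines a pairing $\sigma$, in which every chord carries its own variable $c$ at one end and $c^*$ at the other. Since $\mm$ is symmetric, the value of the term depends only on $\sigma$ and on the order in which its chords are averaged. Hence the limit exists and is a sum over pairings. The term of $\sigma$ is an average of iterated means, in which the chords of each color are put in a uniformly distributed order.

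Fix $\sigma$ and an order. We claim that at each stage the expression is a product of traces of words and one harmonic form evaluated on words, and that this form is cyclically harmonic in the circle case. Consider the next chord, with variable $c$. All other remaining variables are held fixed.
\begin{itemize}
\item If $c$ and $c^*$ lie in the same trace, or in the same argument of the form, then Definition \ref{system}(ii) replaces $cbc^*$ by $\tau(b)$.
\item If they lie in different arguments of the form, Lemma \ref{chord} replaces the part between them by its trace, and the form by $\Psi$. The form does not change if the two arguments are neighbors.
\item If they lie in different factors, then one of these factors is $\tau(xc)$ or $\tau(xc^*)$ and the rest is bounded. The mean is zero by Lemma \ref{two}.
\end{itemize}
In the circle case the second rule is applied after a cyclic relabeling. For neighbors we use the arc passing directly from one to the other, which needs only (L$_2$). For the first long chord, both arcs meet at most $r$ words. So Lemma \ref{chord} applies, and the new form has at most $r$ variables. It is therefore a multiple of the trace of their product, and from then on only traces occur.

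If two chords cross, then averaging the earlier one puts the ends of the later one in different factors, and the result is zero. If $\sigma$ is noncrossing, each chord splits one factor in two, and at the end there is one factor for each face. In the circle case without long chords, the arcs that are cut off are nested or disjoint, and the face outside all of them is the only one meeting every word. This gives (i) and (ii). Only long chords can change the form, and the order induced on the long chords of each color is again uniform. This proves the assertion about $\Psi_\sigma$ and $\kappa_\sigma$.
\end{proof}

In a noncrossing pairing, the letters under an internal chord are paired among themselves. Summing first over the internal chords therefore amounts to applying $V$ to each word. Hence
\begin{equation}\label{nointernal}
\hPhi(W(w_0),\dots,W(w_r))=\sum_{\sigma\text{ without internal chords}}\Phi_\sigma(w_0,\dots,w_r).
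\end{equation}
For the pairings in (\ref{nointernal}), different coefficients of one word lie on different faces, since otherwise the letters between them would be paired among themselves.

\begin{lemma}\label{separate}
Fix all arguments of $\hPhi$ but one to be words with contractive coefficients and total degree $k$. Then
$$|\hPhi(w_0,\dots,a,\dots,w_r)|\le2\cdot8^k\,\|\Phi\|\,\|\lambda(a)\|,\qquad\forall\ a\in\mathcal P.$$
\end{lemma}

\begin{proof}
Let $a=W(w)$ with $w=x_0s_{\alpha_1}\cdots s_{\alpha_d}x_d$. As in (\ref{nointernal}), only pairings with no chord internal to $w$ contribute. For these $d\le k$, and the colors in $w$ are determined by the pairing. There are at most $\sum_{d\le k}2^{k+d}\le8^k$ such patterns. In each of them $x_0,\dots,x_d$ lie on different faces. By Proposition \ref{planar}, the contribution of the pattern has the form $f(\Theta(a))$, where $f\in\A^*$, $\|f\|\le\|\Phi\|$, and
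$$\Theta(W(w))=x_t\prod_{i\ne t}\tau(u_ix_i)$$
for some index $t$ and contractions $u_i\in\A$. Here $\Theta(W(w'))=0$ for words $w'$ with any other sequence of colors. It suffices to prove that $\|\Theta(a)\|\le2\|\lambda(a)\|$ on $\mathcal P$.

Put $L=\ell_{\alpha_t}^*u_{t-1}\cdots\ell_{\alpha_1}^*u_0$ and $R=u_d\ell_{\alpha_d}\cdots u_{t+1}\ell_{\alpha_{t+1}}$, where an empty product is $1$. If $t=0$ or $t=d$, then (\ref{fock}) and (\ref{wick}) give $\Theta(a)=E(L\lambda(a)R)$. Otherwise write $L=\ell_{\alpha_t}^*L'$ and $R=R'\ell_{\alpha_{t+1}}$, and put $S=L'\lambda(a)R'$. We claim that
$$\Theta(a)=E\big(\ell_{\alpha_t}^*(S-E(S))\ell_{\alpha_{t+1}}\big).$$
Indeed, $S$ reduces by (\ref{fock}) to a sum of normal products, and only those of type $(1,1)$ contribute to the right side. They come only from the normal products of type $(t,d-t)$ in (\ref{wick}), and on these the claim follows from (\ref{fock}). In both cases $\|\Theta(a)\|\le2\|\lambda(a)\|$.
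\end{proof}

We have no control of the norms of the elements $\pi_m(a)$ as $m\to\infty$. The next theorem shows that none is needed.

\begin{theorem}\label{extension}
The form $\hPhi$ factors through $\lambda$ in each variable and extends to a form on $\B$, again denoted by $\hPhi$, with $\|\hPhi\|\le\|\Phi\|$.

In the line case, suppose further that $p\in\A$ is a projection, $f$ and $f'$ are states, and
\begin{equation}\label{cornerbound}
|\Phi(x_0,\dots,x_r)|\le C\,f(x_0x_0^*)^{1/2}\,\|x_1\|\cdots\|x_{r-1}\|\,f'(x_r^*x_r)^{1/2}
\end{equation}
whenever $x_1,\dots,x_{r-1}\in p\A p$. Then $\hPhi$ satisfies the same inequality, with $f\circ E$, $f'\circ E$ and $p\B p$ in place of $f$, $f'$ and $p\A p$.
\end{theorem}

\begin{proof}
Let $\mathcal E$ consist of the formal series $a=\sum_ka^{[k]}$ with the following property. For some constants $C_0$ and $R$, each $a^{[k]}$ is a linear combination of words of degree $k$ with contractive coefficients, with scalars of total modulus at most $C_0R^k/k!$. This is a $*$-algebra containing $\mathcal P$ and the series $e^{is_\alpha}$. Both $\pi_m$ and $\lambda$ extend to $\mathcal E$ by norm convergent sums.

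Since $\sum_k(k-1)!!\,R^k/k!<\infty$ for all $R$, inequality (\ref{moment}) and dominated convergence show that the limit defining $\hPhi$ exists on $\mathcal E$ and can be computed term by term. Since $\sum_k8^kR^k/k!<\infty$, Lemma \ref{separate} gives:
\begin{enumerate}
\item[($*$)] on $\mathcal E$, the form $\hPhi$ is continuous in each variable separately for the seminorm $\|\lambda(\cdot)\|$.
\end{enumerate}

Let $\mathcal C_0$ be the $*$-algebra freely generated by $\A$ and unitaries $v_\alpha$, $\alpha\in I$, and let $\mathcal C$ be its universal C$^*$-completion. Map $\mathcal C_0$ to $\mathcal E$ by $v_\alpha\mapsto e^{is_\alpha}$. Each $\pi_m$ then gives $*$-homomorphisms $\mathcal C\to\A$, which are contractive. So $\hPhi$ gives a form on $\mathcal C$ of norm at most $\|\Phi\|$. The homomorphism $\lambda:\mathcal C\to\B$ is onto, because $\|\lambda(s_\alpha)\|\le2<\pi$.

By ($*$), the form on $\mathcal C$ vanishes when one argument lies in $\ker\lambda$ and the others lie in $\mathcal C_0$. By density, the others may be arbitrary in $\mathcal C$. The form therefore descends to a form $\Phi_\B$ on $\B=\mathcal C/\ker\lambda$ of norm at most $\|\Phi\|$. The identity
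$$\hPhi(a_0,\dots,a_r)=\Phi_\B(\lambda(a_0),\dots,\lambda(a_r))$$
holds for $a_j$ in the image of $\mathcal C_0$. By ($*$), it extends to $\mathcal E$, one variable at a time. This proves the first assertion.

For the second, apply (\ref{cornerbound}) to $\pi_m(a_0),\,p\pi_m(a_1)p,\dots,p\pi_m(a_{r-1})p,\,\pi_m(a_r)$ with $a_j\in\mathcal C_0$, and use the Cauchy--Schwarz inequality for $\EE_m$. Formula (\ref{nointernal}), applied to the one-variable form $f$, says that $\lim_m\EE_mf(\pi_m(a))=f(E\lambda(a))$, and likewise for $f'$. We obtain the desired inequality with the norms of $a_1,\dots,a_{r-1}$ taken in $\mathcal C$. It passes to $\mathcal C$ by continuity, and then to the quotient $\B$.
\end{proof}

\section{Inequalities for harmonic maps}

Fix $n\ge1$ and take $I=\{*,0,1,\dots,n\}$. From now on we work in $\B$ and write $s_\alpha$ for $\lambda(s_\alpha)$. By (\ref{wick}), $E$ is scalar valued on $C^*(1,s_*)$, where it is integration against the semicircle law. Fix a unitary $b\in C^*(1,s_*)$ with $E(b)=0$. For example, take $b=\exp(2\pi iF(s_*))$, where $F$ is the distribution function of that law.

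For a self-adjoint unitary $U\in\A$ with $\tau(U)=0$, and for $k\ge0$, put
$$g_k=b(Ub)^k,\qquad g_k^{(j)}=\begin{cases}g_k,&j\text{ odd},\\ g_k^*,&j\text{ even}.\end{cases}$$
These are unitaries, and $g^{(j)}_{k+l+1}=g^{(j)}_kUg^{(j)}_l$.

\begin{lemma}\label{pingpong}
We have $E(g_kg_l^*)=E(g_k^*g_l)=\delta_{kl}$. If $x\in\A$ and $\tau(x)=\tau(xU)=0$, then
$$\Big\|\sum_{k=0}^{K-1}g_kxg_k^*\Big\|\le2\sqrt K\,\|x\|.$$
\end{lemma}

\begin{proof}
Let $Q=\ell_*\ell_*^*$. By (\ref{fock}), $QaQ=\tau(a)Q$ for $a\in\A$. By (\ref{wick}), $(1-Q)b(1-Q)=E(b)(1-Q)=0$. So $Q$ and $UQU$ are orthogonal, and $e=1-Q-UQU$ is a projection commuting with $U$. The unitary $U$ maps the range of $e+Q$ into that of $1-Q$, and $b$ maps the latter into the range of $Q$. Thus $v=bU$ satisfies $v^ke=Qv^ke$ for $k\ge1$. It follows that the projections $v^kev^{-k}$ are mutually orthogonal. The summand $d=0$ of the Fock module lies in the range of $e$, so $E(v^k)=0$ for $k\ne0$. As $g_k=v^{k+1}U$, the first assertion follows.

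Put $x'=UxU$. The trace conditions give $(1-e)x'(1-e)=0$. Hence the sum to be estimated equals
$$\sum_{k=1}^Kv^kex'v^{-k}+\sum_{k=1}^Kv^k(1-e)x'ev^{-k}.$$
The terms of the first sum have orthogonal ranges, and so do the adjoints of the terms of the second. Each sum has norm at most $\sqrt K\|x\|$.
\end{proof}

Now let $U$ vary in a family of self-adjoint unitaries of trace zero of the form
\begin{equation}\label{family}
U_\theta=e^{i\theta}Y+D+e^{-i\theta}Y^*,\qquad Y,D\in\A,\quad\theta\in\mathbb R.
\end{equation}
The $g_k$ then depend on $\theta$. For a continuous function $f$ of $\theta$, write $[f]=\frac1{2\pi}\int_0^{2\pi}e^{-in\theta}f(\theta)\,d\theta$. For nonnegative integers $q=(q_0,\dots,q_{n+1})$, put $\kappa(q)=1$ if there are integers $l_0,\dots,l_n\ge0$ with
$$q_0=l_0,\qquad q_j=l_{j-1}+l_j+1\quad(1\le j\le n),\qquad q_{n+1}=l_n,$$
and put $\kappa(q)=0$ otherwise.

\begin{lemma}\label{top}
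{\rm(a)} In the line case, with $r=n+1$,
$$\Big[\hPhi\big(g_{q_0}^{(0)},g_{q_1}^{(1)},\dots,g_{q_{n+1}}^{(n+1)}\big)\Big]=\kappa(q)\,\Phi(1,Y,\dots,Y,1).$$
{\rm(b)} In the circle case, with $r=n$, let $x\in\A$ satisfy $\tau(x)=\tau(xU_\theta)=0$ for all $\theta$. Then
$$\Big[\hPhi\big(g_{q_{n+1}}^{(n+1)}\,x\,g_{q_0}^{(0)},\ g_{q_1}^{(1)},\dots,g_{q_n}^{(n)}\big)\Big]=\kappa(q)\,\Phi(x,Y,\dots,Y).$$
\end{lemma}

\begin{proof}
First replace $b$ by a polynomial in $s_*$ with $E(b)=0$, that is, by a linear combination of the elements $\lambda(W(s_*^d))$ with $d\ge1$. By (\ref{concat}), each $g_k^{(j)}$ is then a linear combination, with scalars independent of $\theta$, of elements $\lambda(W(w))$. The coefficients of these words $w$ are the $k$ displayed copies of $U_\theta$ and otherwise $1$. We apply (\ref{nointernal}). A face carrying only coefficients $1$ and $U_\theta$ has trace $0$ or $1$, independently of $\theta$.

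(a) Each word has at most one coefficient on the unbounded face $F_0$. For the first and the last word this coefficient is $1$. By Proposition \ref{planar}, $\Phi_\sigma$ is therefore a trigonometric polynomial of degree less than $n$, unless each of the $n$ middle words has a copy of $U_\theta$ on $F_0$. In that case there is no long chord, and the factor of $F_0$ is $\Phi(1,U_\theta,\dots,U_\theta,1)$, whose $n$-th Fourier coefficient is $\Phi(1,Y,\dots,Y,1)$.

Choosing these copies of $U_\theta$ amounts to writing $g_{q_j}^{(j)}=g_{k_j}^{(j)}U_\theta g_{l_j}^{(j)}$ with $k_j+l_j+1=q_j$ for $1\le j\le n$. Put $l_0=q_0$ and $k_{n+1}=q_{n+1}$. The letters of $g_{l_j}^{(j)}$ must be paired with those of $g_{k_{j+1}}^{(j+1)}$ by nested chords. By (\ref{fock}) and (\ref{wick}), the total weight of these chords is $\tau E(g_{l_j}^{(j)}g_{k_{j+1}}^{(j+1)})$. So (a) holds with $\kappa(q)$ replaced by
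$$\sum_{k_j+l_j+1=q_j}\ \prod_{j=0}^n\tau E\big(g_{l_j}^{(j)}g_{k_{j+1}}^{(j+1)}\big).$$
By Theorem \ref{extension}, both sides are norm continuous in $b$, so the identity holds for the unitary $b$. For this $b$ the sum is $\kappa(q)$, by Lemma \ref{pingpong}.

(b) Since $\tau(x)=0$, formula (\ref{concat}) also applies to the first argument. The face containing $x$ has trace $\tau(x)$ or $\tau(xU_\theta)$, which is zero. So only pairings with no long chord and with $x$ on $F_0$ contribute. The computation is now the same as in (a).
\end{proof}

The next two lemmas reduce arbitrary arguments to those occurring in Lemma \ref{top}. Call $(x_1,\dots,x_n)$ a \emph{null string} if the $x_j$ are contractions in some $M_d(\A)$ and $x_jx_{j+1}=0$ for $1\le j<n$.

\begin{lemma}\label{dilate}
Let $(x_1,\dots,x_n)$ be a null string in $M_d(\A)$, and let $N=2(n+1)d$. There is a family (\ref{family}) of self-adjoint unitaries of trace zero in $M_N(\A)$ with the following properties.
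\begin{enumerate}
\item[(a)] $\|\phi^{(N)}(Y,\dots,Y)\|=\|\phi^{(d)}(x_1,\dots,x_n)\|$ for every $\phi:\A^n\to B(H)$.
\item[(b)] If $n\ge2$ and $x_0\in M_d(\A)$, there is $x\in M_N(\A)$ with $\tau(x)=\tau(xU_\theta)=0$ for all $\theta$, and $\Phi^{(N)}(x,Y,\dots,Y)=\Phi^{(d)}(x_0,x_1,\dots,x_n)$ for every form $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_{ij}$, $0\le i,j\le n$, be matrix units, and put $Y_0=\sum_{j=1}^ne_{j-1,j}\otimes x_j$. This is a contraction with $Y_0^2=0$. So $S_\theta=e^{i\theta}Y_0+e^{-i\theta}Y_0^*$ satisfies $S_\theta^2=Y_0Y_0^*+Y_0^*Y_0\le1$, and $D_0=(1-S_\theta^2)^{1/2}$ does not depend on $\theta$. Take
$$U_\theta=\begin{pmatrix}S_\theta&D_0\\D_0&-S_\theta\end{pmatrix},\qquad Y=\begin{pmatrix}Y_0&0\\0&-Y_0\end{pmatrix},\qquad x=\begin{pmatrix}e_{n0}\otimes x_0&0\\0&0\end{pmatrix}.$$
The assertions follow because $e_{01}e_{12}\cdots e_{n-1,n}$ is the only nonzero product of $n$ of the units $e_{j-1,j}$, and the $(0,n)$ entry of $S_\theta$ is zero when $n\geq2$.
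\end{proof}

\begin{lemma}\label{reduce}
Let $n\ge2$, and let $\phi$ be a harmonic $n$-cochain with values in $B(H)$ or $\A^*$. Then
$$\phi(x_1,\dots,x_n)=P_\mu\phi^\circ(x_1,\dots,x_n)+\sum_{j=2}^n\psi_j(x_1,\dots,x_{j-1}x_j,\dots,x_n),$$
where $\psi_j$ is a harmonic $(n-1)$-cochain with $\|\psi_j\|\le2^{n-j}\|\phi\|$, and $\phi^\circ$ is a cochain with the following property. Every value of an amplification of $\phi^\circ$ at contractions is, up to zero rows and columns, $2^{n-1}$ times the value of an amplification of $\phi$ at a null string.
\end{lemma}

\begin{proof}
Regard $\phi$ as a linear map on $\A^{\otimes n}$. For a tensor $t$, put $t\,dx=t\otimes x-tx\otimes1$, where $x$ multiplies the last factor of $t$. Let $t_j=(x_1\otimes\dots\otimes x_j)\,dx_{j+1}\cdots dx_n$. Then $t_n=x_1\otimes\dots\otimes x_n$ and
$$t_j-t_{j-1}=(x_1\otimes\dots\otimes x_{j-1}x_j\otimes1)\,dx_{j+1}\cdots dx_n.$$
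Thus $\phi(t_j-t_{j-1})=\psi_j'(x_1,\dots,x_{j-1}x_j,\dots,x_n)$ for an $(n-1)$-cochain $\psi_j'$ of norm at most $2^{n-j}\|\phi\|$. Put $\phi^\circ(x_1,\dots,x_n)=\phi(t_1)$ and $\psi_j=P_\mu\psi_j'$. The projection $P_\mu$ fixes $\phi$, and it commutes with multiplying two adjacent arguments. Applying it to $\phi(t_n)=\phi(t_1)+\sum_j\phi(t_j-t_{j-1})$ gives the formula.

Let $x_1,\dots,x_n$ be contractions in $M_d(\A)$. The rows $\rho_j=2^{-1/2}(1,\,-x_j)$ and the columns $\gamma_j=2^{-1/2}\binom{x_j}{1}$ are contractions with $\rho_j\gamma_j=0$. Omitting the amplifications from the notation, we have
$$\phi^\circ(x_1,\dots,x_n)=2^{n-1}\phi(x_1\rho_2,\ \gamma_2\rho_3,\ \dots,\ \gamma_{n-1}\rho_n,\ \gamma_n).$$
After padding with zeros, the arguments on the right form a null string.
\end{proof}

\begin{theorem}\label{liouville}
Every cyclically harmonic form on a Dixmier system satisfies
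$$\Phi(x_0,\dots,x_n)=\Phi(1,\dots,1)\,\tau(x_0x_1\cdots x_n),\qquad n\geq 1.$$
That is, {\rm(L$_q$)} holds for all $q\geq 2$.
\end{theorem}

\begin{proof}
The case $n=1$ is Lemma \ref{two}. Let $n\ge2$ and assume (L$_q$) for $q\le n$. Let $(x_1,\dots,x_n)$ be a null string in $M_d(\A)$, let $x_0\in M_d(\A)$, and take $N$, $U_\theta$, $Y$ and $x$ from Lemma \ref{dilate}. By Remark \ref{amplify}, the form $\Psi=\Phi^{(N)}$ on $M_N(\A)$ is in the circle case.

Fix $K\geq1$. For $0\le k<K$, put $k'=k$ if $n$ is even and $k'=K-1-k$ if $n$ is odd. Then $\kappa(k,K,\dots,K,k')=1$. Let
$$z=\sum_{k=0}^{K-1}g_{k'}^{(n+1)}\,x\,g_k^*.$$
By Lemma \ref{top}(b),
$$\Big[\widehat\Psi\big(z,g_K^{(1)},\dots,g_K^{(n)}\big)\Big]=K\,\Psi(x,Y,\dots,Y).$$
If $n$ is even, then $z=\sum_kg_kxg_k^*$. If $n$ is odd, then $g_Kz=\sum_kg_k(U_\theta x)g_k^*$. In both cases Lemma \ref{pingpong} gives $\|z\|\le2\sqrt K\|x\|$. By Theorem \ref{extension},
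$$K\,|\Psi(x,Y,\dots,Y)|\le2\sqrt K\,\|x\|\,\|\Psi\|.$$
Letting $K\to\infty$, we get $\Phi^{(d)}(x_0,x_1,\dots,x_n)=0$.

Since $x_0$ is arbitrary, the amplifications of the cochain $\phi:\A^n\to\A^*$ associated with $\Phi$ vanish on null strings. So $\phi^\circ=0$ in Lemma \ref{reduce}. Each $\psi_j$ corresponds to a cyclically harmonic form in $n$ variables, which is a multiple of the trace of their product by (L$_n$). Hence the same is true of $\Phi$.
\end{proof}

The line case of section 4 is now available for every harmonic form. Define $C_1=5$ and $C_n=2^{n-1}(5^n+C_{n-1})$ for $n\geq2$.

\begin{theorem}\label{cb}
Let $(\A,\tau,\mu)$ be a Dixmier system with a unital representation on $H$. Every harmonic cochain $\phi:\A^n\to B(H)$ is completely bounded, and $\|\phi\|_{cb}\le C_n\|\phi\|$.
\end{theorem}

\begin{proof}
It suffices to show that
\begin{equation}\label{nullbound}
\|\phi^{(d)}(x_1,\dots,x_n)\|\le5^n\|\phi\|\qquad\text{for every null string.}
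\end{equation}
For $n=1$ this is the theorem. For $n\ge2$ it gives $\|P_\mu\phi^\circ\|_{cb}\le2^{n-1}5^n\|\phi\|$ in Lemma \ref{reduce}, and the theorem follows by induction.

Take $N$, $U_\theta$ and $Y$ from Lemma \ref{dilate}, and work with the Dixmier system $M_N(\A)$. For unit vectors $\zeta,\eta\in H^N$, the form
$$\Phi(a_0,\dots,a_{n+1})=\langle a_0\,\phi^{(N)}(a_1,\dots,a_n)\,a_{n+1}\zeta,\eta\rangle$$
is harmonic. Let $p\in M_N(\mathbb C)$ be a diagonal matrix unit, so that $\tau(p)=1/N$. Then $\Phi$ satisfies (\ref{cornerbound}) with $C=\|\phi\|$ and the vector states of $\eta$ and $\zeta$.

Put
$$y_j=\frac1N\sum_{q=1}^{2N-1}g_q^{(j)}\quad(1\le j\le n),\qquad y_j=\frac1{\sqrt N}\sum_{q=0}^{N-1}g_q^{(j)}\quad(j=0,\,n+1).$$
Each of the $N^{n+1}$ choices of $l_0,\dots,l_n\in\{0,\dots,N-1\}$ gives a different $q$ with $\kappa(q)=1$ occurring in these sums. So Lemma \ref{top}(a) gives
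\begin{equation}\label{lower}
\big[\hPhi(y_0,\dots,y_{n+1})\big]=\kappa\,\langle\phi^{(N)}(Y,\dots,Y)\zeta,\eta\rangle\qquad\text{with }\kappa\ge1.
\end{equation}

Next we use the remaining colors to move $y_1,\dots,y_n$ into the corner $p\B p$. Put
$$\tilde y_0=\sqrt N\,y_0s_0p,\qquad\tilde y_j=N\,ps_{j-1}y_js_jp\quad(1\le j\le n),\qquad\tilde y_{n+1}=\sqrt N\,ps_ny_{n+1}.$$
We claim that
\begin{equation}\label{same}
\hPhi(\tilde y_0,\dots,\tilde y_{n+1})=\hPhi(y_0,\dots,y_{n+1}).
\end{equation}
By linearity and continuity, it is enough to check this when the $y_j$ are words in the color $*$. Each color $j\in\{0,\dots,n\}$ then occurs exactly twice, so its two letters must be paired. This chord is not long, crosses no other chord, and cuts off a face of trace $\tau(p)=1/N$. The resulting factor $N^{-(n+1)}$ cancels the scalar factors in the $\tilde y_j$. So (\ref{same}) follows from Proposition \ref{planar}.

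It remains to estimate the $\tilde y_j$. Let $y,y'$ lie in the C$^*$-algebra generated by $M_N(\A)$ and $s_*$, and let $i,j\in\{0,\dots,n\}$. By (\ref{fock}) and (\ref{wick}),
$$\ell_i^*y\ell_j=\delta_{ij}\,\tau E(y),\qquad E(ys_jps_jy')=\tfrac1NE(yy'),\qquad\|p\ell_j\|=N^{-1/2}.$$
With Lemma \ref{pingpong}, this gives $E(\tilde y_0\tilde y_0^*)=E(\tilde y_{n+1}^*\tilde y_{n+1})=1$. For $1\le j\le n$ we have $\|y_j\|\le2$ and
$$\|y_j\ell_j\|^2=\|\ell_{j-1}^*y_j\|^2=\frac{2N-1}{N^2}\le\frac2N.$$
Since $\ell_{j-1}^*y_j\ell_j=0$,
$$\|\tilde y_j\|\le N\big(\|p\ell_{j-1}y_j\ell_j\|+\|\ell_{j-1}^*y_j\ell_j^*p\|+\|p\ell_{j-1}y_j\ell_j^*p\|\big)\le2\sqrt2+2<5.$$
By the second part of Theorem \ref{extension}, the left side of (\ref{same}) has modulus at most $5^n\|\phi\|$ for every $\theta$. Now (\ref{lower}) and Lemma \ref{dilate}(a) give (\ref{nullbound}).
\end{proof}

\section{Hochschild cohomology of arbitrary von Neumann algebras}

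\begin{proposition}\label{retract}
Let $\M$ be a von Neumann algebra. Let $\X$ be either a weak-$*$ closed $\M$-bimodule in $B(H)$, for a normal unital representation of $\M$, or the predual $\M_*$. There are bounded linear operators $T$ and $h$ on the $\X$-valued cochains which satisfy (\ref{prism}) and have the following property for every $k$-cochain $\phi$, $k\geq 1$.
\begin{enumerate}
\item[(a)] If $\X\subseteq B(H)$, then $\|T\phi\|_{cb}\le C_k\|\phi\|$, and $h\phi$ is completely bounded whenever $\phi$ is.
\item[(b)] If $\X=\M_*$, then $T\phi(x_1,\dots,x_k)=x_1\cdots x_kf$ for a tracial functional $f\in\M_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
All operators will be built from the limits in Lemma \ref{homotopy}, so $h$ will preserve complete boundedness. In case (b) we take limits in $\M^*$, and apply the bimodule projection $\M^*\to\M_*$ at the end.

Let $\Z$ be the center of $\M$. Let $(T_1,h_1)$ be a limit of $(T_\nu,h_\nu)$ along a F{\o}lner net for the abelian group of unitaries of $\Z$. Every cochain in the range of $T_1$ is \emph{central}, in the sense that
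$$z\phi(x_1,\dots,x_k)=\phi(x_1,\dots,zx_j,\dots,x_k)=\phi(x_1,\dots,x_k)z,\qquad z\in\Z,\quad 1\le j\le k.$$
The central cochains form a subcomplex which is preserved by all $T_\nu$ and $h_\nu$. It suffices to construct a pair $(T_2,h_2)$ on this subcomplex, for then $T=T_2T_1$ and $h=h_1+h_2T_1$ satisfy (\ref{prism}). The subcomplex splits along any finite central decomposition of $\M$, so we may treat three cases separately. The first two are handled by classical arguments (compare \cite{CES}, \cite{CS}).

\emph{Case 1: $\M$ is finite of type I.} Write $\M=\prod_dM_d(\Z_d)$ with $\Z_d$ abelian. Let $G_d$ be the finite group generated by the clock and shift matrices in $M_d(\mathbb C)$. The group $\prod_dG_d$ is nilpotent, hence amenable. Take a limit along a F{\o}lner net for it. Then $T_2\phi$ is multimodular over each $M_d(\Z_d)$. On that summand it equals $x_1\cdots x_k\xi$, where $\xi=T_2\phi(1,\dots,1)$ commutes with $M_d(\Z_d)$. By normality the same holds on $\M$ (in case (b), after projecting to $\M_*$).

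\emph{Case 2: $\M$ is properly infinite.} Let $\nu$ be uniform on $N$ isometries $v_1,\dots,v_N$ with orthogonal ranges. Let $g_j$ be the row $(v_1,\dots,v_N)u_j$, where the $u_j$ are independent uniform signed permutation matrices. For $x_j\in M_N(\M)$,
$$(T_\nu\phi)^{(N)}(x_1,\dots,x_k)=\EE\,g_0^*\phi(g_0x_1g_1^*,\dots,g_{k-1}x_kg_k^*)g_k.$$
In case (a) this gives $\|(T_\nu\phi)^{(N)}\|\le\|\phi\|$. In case (b) the same bound holds for the amplified form, and evaluating that form on $1\otimes x_0,\dots,1\otimes x_k$ gives $\|T_\nu\phi\|\le\|\phi\|/N$. Take a limit as $N\to\infty$.

\emph{Case 3: $\M$ is of type II$_1$.} For a finite set $\mathcal F\subseteq\M$, take $\A$ and $\mu$ from Lemma \ref{measure}. Define $P_\mu$ on cochains of $\M$ as in section 3, and put $\psi=P_\mu\phi$. This is a central cochain with $\|\psi\|\le\|\phi\|$, and it satisfies the identities of Definition \ref{harmonic} on all of $\M$.

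For a character $\chi$ of $\Z$, let $J_\chi$ be the closed ideal of $\M$ generated by $\ker\chi$, and let $\A_\chi$ be the image of $\A$ in $\M/J_\chi$. With the trace $\chi\circ\ctr$ and the image of $\mu$, it is a Dixmier system. Condition (iii) of Definition \ref{system} holds because $\A_\chi$ contains unital copies of all matrix algebras.

In case (a), $\psi$ takes values in the commutant $\Z'$ of the image of $\Z$ in $B(H)$. Let $\rho$ be an irreducible representation of the C$^*$-algebra $\Z'$. Then $\Z$ acts under $\rho$ by a character $\chi$. Hence $\rho\circ\psi$ factors through $\M/J_\chi$ with the same norm, and restricts to a harmonic cochain on $\A_\chi$. By Theorem \ref{cb}, this restriction has completely bounded norm at most $C_k\|\phi\|$. Taking the supremum over $\rho$, we get
\begin{equation}\label{localcb}
\|\psi|_{\A^k}\|_{cb}\le C_k\|\phi\|.
\end{equation}

In case (b), consider the weak-$*$ compact convex set of central, cyclically harmonic forms $\Psi$ on $\M^{k+1}$ with $\|\Psi\|\le1$. For a central projection $z$ we have $\|\Psi\|=\|z\Psi\|+\|(1-z)\Psi\|$. So a nonzero extreme point satisfies $z\Psi\in\{0,\Psi\}$ for all such $z$, and therefore factors through some $\M/J_\chi$. By Theorem \ref{liouville} for $\A_\chi$,
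\begin{equation}\label{localtrace}
\Psi(x_0,\dots,x_k)=\Psi(\ctr(x_0\cdots x_k),1,\dots,1),\qquad x_j\in\A.
\end{equation}
By the Krein--Milman theorem and scaling, (\ref{localtrace}) holds for the form associated with $\psi$.

Finally, take a limit of the operators $P_\mu$ and their homotopies along a cofinal ultrafilter on the finite subsets $\mathcal F$ of $\M$. Every finite set of arguments eventually lies in $\A$. So in the limit (\ref{localcb}) and (\ref{localtrace}) hold on all of $\M$. This gives (a). It also gives (b), since the normal part of a tracial functional is tracial.
\end{proof}

We can now prove the main results.

\begin{theorem}\label{main1}
Let $\M$ be a von Neumann algebra with a normal unital representation on $H$, and let $\X\subseteq B(H)$ be a weak-$*$ closed $\M$-bimodule. Then the natural map $H^k_{cb}(\M,\X)\to H^k(\M,\X)$ is an isomorphism for every $k\geq1$. In particular,
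$$H^k(\M,B(H))=0\quad\text{and}\quad H^k(\M,\M)=0,\qquad\forall\ k\ge1.$$
\end{theorem}

\begin{proof}
Take $T$ and $h$ from Proposition \ref{retract}. If $\phi$ is a bounded cocycle, then $\phi=T\phi+\partial h\phi$, and $T\phi$ is a completely bounded cocycle. So the map is onto.

Suppose that $\phi=\partial\psi$ is completely bounded and $\psi$ is bounded. If $k=1$, then $\psi\in\X$ and there is nothing to prove. If $k\geq 2$, then $\phi=\partial(T\psi+h\phi)$, and $T\psi+h\phi$ is completely bounded. So the map is one-to-one.

The last assertion follows from Theorem \ref{known}(a). The representation need not be faithful here, because $T\phi$ is central and so factors through the image of $\M$ in $B(H)$.
\end{proof}

\begin{theorem}\label{main2}
For every von Neumann algebra $\M$,
$$H^k(\M,\M_*)=0,\qquad\forall\ k\ge1.$$
\end{theorem}

\begin{proof}
By Proposition \ref{retract}, a $k$-cocycle is cohomologous to a cocycle of the form $f_k(x_1,\dots,x_k)=x_1\cdots x_kf$, with $f\in\M_*$ tracial. For odd $j$ we have $\partial f_j=f_{j+1}$. If $k$ is odd, the cocycle identity therefore gives $f=0$. If $k$ is even, then $f_k=\partial f_{k-1}$.
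\end{proof}

The same conclusions follow for C$^*$-algebras.

\begin{corollary}\label{cstar}
Let $\A$ be a C$^*$-algebra with a nondegenerate representation on $H$, and let $\mathcal N\subseteq B(H)$ be an injective von Neumann algebra containing the image of $\A$. Then
$$H^k(\A,B(H))=H^k(\A,\mathcal N)=H^k(\A,\A^*)=0,\qquad\forall\ k\ge1.$$
\end{corollary}

\begin{proof}
By Theorem \ref{known}(d), a cocycle with values in $B(H)$ extends to a separately normal cochain on $\A^{**}$. The extension is a cocycle by separate continuity. It is a coboundary by Theorem \ref{main1}, and we restrict a primitive to $\A$. If the cocycle takes values in $\mathcal N$, we compose this primitive with a conditional expectation of $B(H)$ onto $\mathcal N$.

For a cocycle with values in $\A^*$, extend the associated $(k+1)$-linear form in the same way. This gives a cocycle on $\A^{**}$ with values in $(\A^{**})_*=\A^*$, and Theorem \ref{main2} applies.
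\end{proof}

\end{document}
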